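# Stable determination of Hölder continuous parameters in the time-harmonic Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse boundary value problem of electromagnetism asks whether tangential boundary fields at one frequency determine the permittivity, conductivity and permeability of a body. Uniqueness is known for Lipschitz parameters, and stability for parameters with more than two derivatives. We show that one derivative is not needed for either property: on any bounded Lipschitz domain, parameters that are Hölder continuous of order $\alpha>16/17$ are determined uniquely and with logarithmic stability. At this regularity the usual limit of large complex frequency is not available. We replace it by the coupled truncation of the real and complex frequencies that Knudsen and Rasmussen used to regularize the Calderón problem. The truncated scattering transform shows that the logarithmic difference of two permittivities with the same data is smoother than the permittivities themselves, and this gain closes the argument.

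## 1. Introduction

Microwave imaging, electromagnetic prospecting and nondestructive testing all infer material properties from fields measured outside a body. The underlying mathematical problem was posed by Somersalo, Isaacson and Cheney [SIC92]. Let $\Omega\subset\mathbb R^3$ be a bounded domain with magnetic permeability $\mu$ and complex permittivity $\gamma$. The real part of $\gamma$ is the electric permittivity, and its imaginary part is the conductivity divided by the frequency $\omega$. A time-harmonic field $X=(E,H)$ satisfies

$$\nabla\times E=i\omega\mu H,\qquad \nabla\times H=-i\omega\gamma E\quad\text{in }\Omega. \tag{1.1}$$

The data are the tangential traces $(\nu\times E,\nu\times H)$ of all solutions. The question is whether they determine $\gamma$ and $\mu$, and how stably.

Colton and Päivärinta [CP92] proved uniqueness for constant $\mu$, and Sun and Uhlmann [SU92] for nearly constant parameters. Global uniqueness for sufficiently smooth parameters is due to Ola, Päivärinta and Somersalo [OPS93], with a simpler proof in [OS96]. The regularity was lowered to $C^1$ by Caro and Zhou [CZ14] and to Lipschitz by Pichler [P18]. These proofs use complex geometrical optics (CGO) solutions in the manner of Sylvester and Uhlmann [SU87], and the last two build on results for the scalar Calderón problem [HT13, CR16]. For the scalar problem, a recent preprint [Pre26] establishes uniqueness in $C^{0,\alpha}$ for $\alpha>(37-2\sqrt{134})/17\approx0.8146$, and another [OAI26] gives a counterexample among bounded measurable conductivities. We know of no uniqueness theorem for (1.1) on the Hölder scale below Lipschitz.

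Problems of this kind are severely ill posed. For the scalar problem, logarithmic stability holds [A88] and cannot be improved to a power law [M01]. For (1.1), logarithmic stability was proved by Hähner [H00] for constant $\mu$ and by Caro [C10] in general, under a priori bounds on more than two derivatives.

In this paper we prove uniqueness and logarithmic stability below Lipschitz regularity, under the following assumptions.

**Assumption 1.** The set $\Omega\subset\mathbb R^3$ is a bounded Lipschitz domain, and $\omega>0$ is fixed.

**Assumption 2** (Parameters and data). For $0<\alpha\le1$ and $\Pi\ge1$, the class $\mathcal D(\alpha,\Pi)$ consists of the pairs of complex-valued functions with

$$\|\gamma\|_{C^{0,\alpha}(\overline\Omega)},\ \|\mu\|_{C^{0,\alpha}(\overline\Omega)}\le\Pi,\qquad \operatorname{Re}\gamma,\ \operatorname{Re}\mu\ge\Pi^{-1}.$$

Let $\mathcal H=H(\operatorname{curl},\Omega)^2$, and let $\mathcal H_0$ be the closure of the test fields. The quotient $\mathcal H/\mathcal H_0$ is the space of pairs of tangential traces. The Cauchy data $\mathcal C(\gamma,\mu)\subset\mathcal H/\mathcal H_0$ are the classes of the solutions of (1.1). As in [C10], we put

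$$\operatorname{dist}(\mathcal C_1,\mathcal C_2)=\max_{j\ne k}\ \sup_{f\in\mathcal C_j,\ \|f\|=1}\ \inf_{g\in\mathcal C_k}\|f-g\|.$$

Our main result is the following.

**Theorem 1.1.** *Let $16/17<\alpha\le1$ and $\Pi\ge1$. There are $C,\sigma>0$, depending only on $\Omega,\omega,\alpha,\Pi$, with the following property. If $(\gamma_1,\mu_1),(\gamma_2,\mu_2)\in\mathcal D(\alpha,\Pi)$ and*

$$\operatorname{dist}\big(\mathcal C(\gamma_1,\mu_1),\mathcal C(\gamma_2,\mu_2)\big)\le\varepsilon,\qquad 0<\varepsilon<1/2,$$

*then*

$$\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}+\|\mu_1-\mu_2\|_{L^\infty(\Omega)}\le C|\log\varepsilon|^{-\sigma}.$$

*In particular, $\mathcal C(\gamma_1,\mu_1)=\mathcal C(\gamma_2,\mu_2)$ implies $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$.*

The theorem needs no smallness, no knowledge of the parameters on $\partial\Omega$, and no non-resonance condition on $\omega$. To our knowledge the stability estimate is new also for Lipschitz and $C^1$ parameters.

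The key idea is taken from Knudsen and Rasmussen [KR22]. They use the scattering transform $\mathbf t(\xi,\zeta)$ only for $|\xi|<M$ and $|\zeta|=M^p$, and keep $|\zeta|$ below a multiple of $|\log\varepsilon|$. In their setting the truncation protects against noise. In ours it is needed even for exact data, because the second-order term of $\mathbf t$ is bounded only by about $|\zeta|^{2-2\alpha}$. With $p=8$, this term is nevertheless small compared with the linear term at frequency $M$. That comparison yields extra regularity for the difference of two media, after which their second-order terms cancel.

Several other ingredients are borrowed. The reduction to a second-order system follows [CP92, OS96]. Averaging over $\zeta$ is due to Haberman and Tataru [HT13], and averaging operator norms to Haberman [H15]. Boundary determination by singular solutions goes back to Alessandrini [A90]. We do not use the results of [Pre26], and we claim no priority over that work for the scalar aspects of the argument.

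We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\Omega,\omega,\alpha,\Pi$ and fixed auxiliary choices. We write $A\lessapprox B$ if a fixed power of $\log\tau$ is also allowed, where $\tau$ is the large parameter below. The dot product is bilinear, $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^3)$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$.

Section 2 introduces the scattering transform and states the method. Section 3 constructs the CGO solutions, treats perturbed data and expands the truncated transform. Section 4 proves Theorem 1.1.

## 2. The full non-linear scattering transform

It suffices to treat $\alpha<1$. We put

$$\delta=1-\alpha\in(0,1/17).$$

Fix an open ball $B_0\supset\overline\Omega$, and let $B$ be the concentric ball whose radius is larger by $2$. Extend the real and imaginary parts of $\gamma$ and $\mu$ by McShane's formula, truncate them to their original ranges, and join them to $1$ with a cutoff. This gives parameters on $\mathbb R^3$ that equal $1$ outside $B_0$ and satisfy Assumption 2 with a larger $\Pi$. For a source $J=(J_E,J_H)\in L^2(B_0)^6$ we consider

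$$\nabla\times E=i\omega(\mu H+J_H),\qquad\nabla\times H=-i\omega(\gamma E+J_E)\quad\text{in }\mathbb R^3. \tag{2.1}$$

Let $a=\frac12\log\gamma$ and $b=\frac12\log\mu$, with the principal branch. Fix an even, nonnegative mollifier $\varphi$ supported in the unit ball. For a large parameter $\tau$ put $f^\sharp=\tau^3\varphi(\tau\,\cdot)*f$ and $f^\flat=f-f^\sharp$. We abbreviate

$$A=\nabla a^\sharp,\quad A'=\nabla b^\sharp,\quad \kappa=\omega e^{a^\sharp+b^\sharp},\quad\rho_a=e^{2a^\flat}-1,\quad\rho_b=e^{2b^\flat}-1 .$$

The letters $U,U'$ denote any of the operators $f\mapsto\partial_j\partial_kf^\sharp$ and $f\mapsto\tau^2f^\flat$. The letter $S$ denotes any of the operators $f\mapsto\tau^{-1}\partial_jf^\sharp$ and $\tau^{-2}U$. With $\ell(\eta)=\min(\langle\eta\rangle,\tau)$ we have

$$|\widehat{Uf}|\lesssim\ell^2|\hat f|,\qquad|\widehat{Sf}|\lesssim\tau^{-1}\ell|\hat f|. \tag{2.2}$$

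For $f\in\{a,b\}$, Hölder continuity and compact support give $\|\hat f\|_{L^2(L\le|\eta|\le2L)}\lesssim L^{-\alpha}$ and

$$\|Uf\|_\infty+\|Uf\|_2\lesssim\tau^{1+\delta},\qquad\|Uf\|_{H^{-1}}+\|\ell\hat f\|_2\lesssim\tau^{\delta},\qquad\|Sf\|_\infty\lesssim\tau^{-\alpha}. \tag{2.3}$$

We say that an operator has *size* $\tau^t$ if it equals $\sum_{|\beta|\le2}(\tau^{-1}\partial)^\beta\circ V_\beta$, where the matrix functions $V_\beta$ are supported in $B$ and $\|V_\beta\|_\infty\lesssim\tau^t$. We call the $V_\beta$ its coefficients.

**Lemma 2.1.** *If $X\in L^2_{\rm loc}$ solves (2.1), then $Y=(\mathsf e,\mathsf h)=(e^{a^\sharp}E,e^{b^\sharp}H)$ solves*

$$(-\Delta-\omega^2+\mathcal V)Y=\sum_{|\beta|\le2}(\tau^{-1}\partial)^\beta J_\beta, \tag{2.4}$$

*where $J_\beta\in L^2(B_0)^6$ and $\|J_\beta\|_2\lesssim\tau^2\|J\|_2$. Here $\mathcal V=\mathcal V_1+\mathcal V_2$ with*

$$\mathcal V_1=\begin{pmatrix}\mathcal L_a&0\\0&\mathcal L_b\end{pmatrix},\qquad
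\mathcal V_2=\begin{pmatrix}A\cdot A+\omega^2-\kappa^2+\mathcal N_a&-\mathcal K_b\\ \mathcal K_a&A'\cdot A'+\omega^2-\kappa^2+\mathcal N_b\end{pmatrix}+\mathcal V_3,$$

$$\mathcal L_f\,v=(\Delta f^\sharp-2\nabla^2f^\sharp)v-2\nabla\nabla\cdot(f^\flat v),\qquad \mathcal K_f\,v=2i\nabla\kappa\times v+i\nabla\times(\kappa\rho_fv).$$

*The coefficients of $\mathcal L_f$ are fixed linear combinations of the functions $Uf$. Those of $\mathcal N_f$ are fixed linear combinations of the products $Sf\,Uf$. The operators $\mathcal V_1,\mathcal V_2,\mathcal V_3$ have sizes $\tau^{1+\delta},\tau^{2\delta},\tau^{3\delta-1}$.*

*Proof.* Put $\mathsf f=\rho_a\mathsf e+e^{-a^\sharp}J_E$ and $\mathsf g=\rho_b\mathsf h+e^{-b^\sharp}J_H$. Then (2.1) and its divergence give

$$(\nabla-A)\times\mathsf e=i\kappa(\mathsf h+\mathsf g),\qquad(\nabla-A')\times\mathsf h=-i\kappa(\mathsf e+\mathsf f),\qquad(\nabla+A)\cdot(\mathsf e+\mathsf f)=0.$$

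Since $A$ and $\kappa$ are smooth, the following identities hold for distributions:

$$(\nabla+A)\times\big((\nabla-A)\times\mathsf e\big)-(\nabla-A)\big((\nabla+A)\cdot\mathsf e\big)=(-\Delta+\Delta a^\sharp+A\cdot A-2\nabla^2a^\sharp)\mathsf e,$$

$$(\nabla+A)\times(\kappa\mathsf h)=\kappa(\nabla-A')\times\mathsf h+2\nabla\kappa\times\mathsf h .$$

Combining them, we obtain

$$\begin{aligned}&(-\Delta+\Delta a^\sharp+A\cdot A-2\nabla^2a^\sharp-\kappa^2)\mathsf e-2i\nabla\kappa\times\mathsf h\\&\qquad=\kappa^2\mathsf f+i(\nabla+A)\times(\kappa\mathsf g)+(\nabla-A)\big((\nabla+A)\cdot\mathsf f\big).\end{aligned}$$

The equation for $\mathsf h$ follows by exchanging $(\mathsf e,\mathsf f,a,i)$ with $(\mathsf h,\mathsf g,b,-i)$.

Move all derivatives on the right to the outside, using $A_j\partial_k=\partial_k\circ A_j-\partial_kA_j$. The terms containing $J$ form the right side of (2.4). In the remaining terms of the last summand insert $\rho_a=2a^\flat+2(a^\flat)^2+O(\tau^{-3\alpha})$. The term linear in $a$ goes into $\mathcal L_a$, the quadratic terms into $\mathcal N_a$, and the rest into $\mathcal V_3$. The terms $\kappa^2\rho_a\mathsf e$ and $iA\times(\kappa\rho_b\mathsf h)$ also go into $\mathcal V_3$. The sizes follow from (2.3). ∎

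We use complex frequencies of the form

$$\zeta=Ru+irv,\qquad \tau\le r\le2\tau,\qquad R=(r^2+\omega^2)^{1/2},$$

where $u,v\in\mathbb R^3$ are orthonormal. Thus $\zeta\cdot\zeta=\omega^2$. Let $p_\zeta(\eta)=|\eta|^2+2\zeta\cdot\eta$, and let $g_\zeta$ be the inverse Fourier transform of $1/p_\zeta$. The Faddeev Green's function $G_\zeta=e^{i\zeta\cdot x}g_\zeta$ is a fundamental solution of $-\Delta-\omega^2$.

We call a distribution *radiating* if it equals $G_\zeta*F$ for a compactly supported distribution $F$. Derivatives of radiating distributions are radiating, and so is every compactly supported distribution.

With $n=u\times v$, the field $X^0=e^{i\zeta\cdot x}y$ given by

$$y=\tau^{-1}(-i\,\zeta\times n,\ i\omega n)=(\zeta/\tau,0)+O(\tau^{-1}) \tag{2.5}$$

solves the equations with $\gamma=\mu=1$. A *CGO solution* is a solution $X\in L^2_{\rm loc}$ of (2.1) with $J=0$ for which $X-X^0$ is radiating. For $\xi\in\mathbb R^3$ with $p_\zeta(\xi)=0$, its *scattering transform* is

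$$\mathbf t(\xi,\zeta)=(\mathbf t^E,\mathbf t^H)=\big\langle(\Delta+\omega^2)X,\ e^{-i(\zeta+\xi)\cdot x}\big\rangle\in\mathbb C^6. \tag{2.6}$$

The distribution in this pairing is supported in $\overline{B_0}$. The pairing does not change when $X$ is modified on a compact set. In particular, $\mathbf t=\langle\mathcal VY,e^{-i(\zeta+\xi)\cdot x}\rangle$.

We choose $\zeta$ at random. Given $0<|\xi|\le2\tau^{1/8}$, put $\theta=\xi/|\xi|$ and complete it to a uniformly distributed, positively oriented orthonormal frame $(\theta_1,\theta_2,\theta)$. Independently, let $r/\tau$ have a fixed density in $C_c^\infty((1,2))$. Set

$$\zeta=-\xi/2+(r^2+\omega^2-|\xi|^2/4)^{1/2}\,\theta_1+ir\theta_2. \tag{2.7}$$

Then $\zeta\cdot\zeta=\omega^2$ and $p_\zeta(\xi)=0$. We write $\mathbb E_\xi$ for the expectation with $\xi$ fixed. We write $\mathbb E$ when only $|\xi|$ is fixed and $\theta$ is uniformly distributed as well. Under $\mathbb E$, rotation invariance shows that both $\zeta$ and $-\zeta-\xi$ have the law of $Ru+irv$, with $(u,v)$ uniformly distributed and independent of $r$.

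**Method 1** (Truncated comparison of two media).

* **Step 1.** Compare the two scattering transforms for $\tau\le T=c\log(1/\varepsilon)$, discarding a small set of complex frequencies.
* **Step 2.** For each $M\le T^{1/8}$, take $\tau=M^8$ and $|\xi|\le2M$. Deduce that $a_1-a_2$ has more than $2-\alpha$ derivatives in $L^2$, up to frequency $T^{1/8}$.
* **Step 3.** Take $\tau=T^{1/16}$, well inside that band. The second-order terms now cancel up to a small error, and an energy estimate finishes the proof.

## 3. Expansion by truncation

Throughout, $\tau\ge\tau_0$, where $\tau_0$ depends only on the a priori data.

### 3.1. The integral equation

Let $d_\zeta(\eta)$ be the distance from $\eta$ to the circle $\{p_\zeta=0\}$, and put

$$W_\zeta=\frac1{\tau(1+d_\zeta)}+\frac1{\tau^2},\qquad W^0_\zeta=\frac{\mathbf 1_{\{d_\zeta\le\tau\}}}{\tau(1+d_\zeta)} .$$

Conjugation by $e^{i\zeta\cdot x}$ turns $\tau^{-1}\partial$ into $\partial_\zeta=\tau^{-1}(\partial+i\zeta)$. We write $m(D)$ for the Fourier multiplier with symbol $m$, and $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm.

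**Lemma 3.1.** *(i) For $|\beta|\le2$ there is a symbol $m_\beta$ with $|m_\beta|\lesssim W_\zeta$ such that $g_\zeta*\partial_\zeta^\beta F=m_\beta(D)F$ in $B$ for all $F\in L^2(B)$.*

*(ii) For $F\in L^2(\mathbb R^3)$ independent of $\zeta$,*

$$\mathbb E\|W_\zeta\hat F\|_2^2\lessapprox\tau^{-2}\|F\|_{H^{-1}}^2+\tau^{-4}\|F\|_2^2,\qquad
\mathbb E\|W^0_\zeta(D)\,F\,W^0_\zeta(D)\|_{HS}^2\lessapprox\tau^{-3}\|F\|_{H^{-1}}^2 .$$

*Proof.* Put $z=\eta+Ru$ and $z_3=z\cdot v$, and let $z'$ be the component of $z$ orthogonal to $v$. Then $p_\zeta=|z|^2-R^2+2irz_3$. Its zero set is $\{z_3=0,\ |z'|=R\}$, and $|p_\zeta|$ is comparable to $d_\zeta(\tau+d_\zeta)$.

(i) We may replace $g_\zeta$ by $\psi g_\zeta$, where $\psi\in C_c^\infty$ equals $1$ near $\overline B-\overline B$. The circle has codimension two. Hence the integral of $1/|p_\zeta|$ over the unit ball centred at $\eta$ is at most $C(1+d_\zeta)^{-1}(\tau+d_\zeta)^{-1}$. Since $\hat\psi$ decays rapidly, $\hat\psi*(1/p_\zeta)$ obeys the same bound. Now use $|\zeta+\eta|\lesssim\tau+d_\zeta$.

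(ii) We have $W_\zeta\lesssim W^0_\zeta+\tau^{-2}$, and $W^0_\zeta(\eta)=0$ for $|\eta|>7\tau$. For $|\eta|\le7\tau$, the quantity $1+d_\zeta(\eta)$ is comparable to $1+|P|$, where

$$P=\tau^{-1}\big(|\eta|^2+2r(u+iv)\cdot\eta\big).$$

The pair $r(u\cdot\eta,v\cdot\eta)/|\eta|$ is a planar projection of a random vector in $\mathbb R^3$ with length at most $2\tau$ and density $O(\tau^{-3})$. So $P$ has density $O(|\eta|^{-2})$ in $\mathbb C$, and $|P|\lesssim\tau$. It follows that $\mathbb E(1+d_\zeta(\eta))^{-2}\lessapprox\langle\eta\rangle^{-2}$, which proves the first estimate.

The squared Hilbert–Schmidt norm is a constant multiple of $\int|\hat F(k)|^2I(k)\,dk$, where

$$I(k)=\int W^0_\zeta(\eta)^2\,W_\zeta^0(\eta+k)^2\,d\eta .$$

This vanishes unless $|k|\lesssim\tau$. Since $(1+d_\zeta)^2\ge(1+|z_3|)(1+||z'|-R|)$, we have $\tau^4I\le I_1I_2$ with

$$I_1=\int_{|z_3|\le\tau}\frac{dz_3}{(1+|z_3|)(1+|z_3+k_3|)},\qquad
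I_2=\int_{|z'|\le4\tau}\frac{dz'}{(1+||z'|-R|)(1+||z'+k'|-R|)} .$$

Direct integration gives $I_1\lessapprox(1+|k_3|)^{-1}$. The same one-dimensional estimate, applied to the average over $R$, bounds the mean of $I_2$ for fixed $(u,v)$ by

$$\frac{C\log\tau}{\tau}\int_{|z'|\le4\tau}\frac{dz'}{1+||z'+k'|-|z'||}\lessapprox\frac{\tau}{1+|k'|}.$$

Here we used $||z'+k'|-|z'||\gtrsim\tau^{-1}|2z'\cdot k'+|k'|^2|$.

One of $|k_3|$ and $|k'|$ is at least $|k|/2$. The means of $(1+|k_3|)^{-1}$ and $(1+|k'|)^{-1}$ over $v$ are both $\lessapprox\langle k\rangle^{-1}$. Thus $\mathbb E\,I(k)\lessapprox\tau^{-3}\langle k\rangle^{-2}$. ∎

Summing over $f\in\{a,b\}$ and the finitely many operators $U$, define

$$N(\zeta)=1+\tau^\alpha\sum\|W_\zeta\widehat{Uf}\|_2,\qquad Z(\zeta)=\tau^{1+\delta}\sum\|W^0_\zeta(D)\,(Uf)\,W^0_\zeta(D)\|_{HS}.$$

We call $\zeta$ *admissible* if $Z(\zeta)\le c_0$, where $c_0$ is a small constant fixed in the next proof. Lemma 3.1, (2.3) and Chebyshev's inequality give

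$$\mathbb E\,N(\zeta)^2=\mathbb E\,N(-\zeta-\xi)^2\lessapprox1,\qquad\mathbb P(\zeta\text{ is not admissible})\lessapprox\tau^{4\delta-1}. \tag{3.1}$$

From now on $\mathcal V,\mathcal V_1,\mathcal V_2$ denote the conjugated operators, with $\partial_\zeta$ in place of $\tau^{-1}\partial$. On $L^2(B)^6$ define

$$K=\mathbf 1_B\,g_\zeta*\mathcal V=\sum_\beta\mathbf 1_B\,m_\beta(D)V_\beta .$$

**Lemma 3.2.** *Let $\zeta$ be admissible.*

*(i) The operator $I+K$ is invertible, and $\|(I+K)^{-1}\mathbf 1_Bm(D)\|_{L^2\to L^2}\lesssim\tau^{-1}$ whenever $|m|\lesssim W_\zeta$.*

*(ii) Equation (2.1) has a unique radiating solution $X\in L^2_{\rm loc}$, and $\|X\|_{L^2(B)}\le e^{C\tau}\|J\|_2$. There is also a unique CGO solution, and its norm in $L^2(B)$ is at most $e^{C\tau}$.*

*Proof.* (i) Let $|m|,|m'|\lesssim W_\zeta$, and split both symbols at $d_\zeta=\tau$. The outer parts are $O(\tau^{-2})$ and the inner parts are $O(W^0_\zeta)$. Hence

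$$\|m'(D)(Uf)m(D)\|\lesssim\tau^{-1-\delta}Z+\tau^{-3}\tau^{1+\delta}.$$

The coefficients of $\mathcal V_2$ contribute $O(\tau^{2\delta-2})$. Therefore

$$\|K\mathbf 1_Bm(D)\|\lesssim\tau^{-1-\delta}Z+\tau^{2\delta-2},\qquad\|K^2\|\lesssim Z+\tau^{3\delta-1}.$$

Choose $c_0$ and $\tau_0$ so that $\|K^2\|\le1/2$. The claim follows from $(I+K)^{-1}=(I-K^2)^{-1}(I-K)$.

(ii) If $X$ is a radiating solution, then $Y$ is radiating too. By (2.4),

$$(I+K)(e^{-i\zeta\cdot x}Y)=\sum_\beta m_\beta(D)(e^{-i\zeta\cdot x}J_\beta)\quad\text{in }B.$$

This gives the estimate. If $J=0$, then $Y$ vanishes in $B$, and hence everywhere by (2.4).

For existence, put $P_E=(\gamma-1)E+J_E$ and $P_H=(\mu-1)H+J_H$, and consider on $L^2(B)^6$ the system

$$E=(\omega^2+\nabla\nabla\cdot)G_\zeta*P_E+i\omega\nabla\times G_\zeta*P_H,\qquad
H=(\omega^2+\nabla\nabla\cdot)G_\zeta*P_H-i\omega\nabla\times G_\zeta*P_E .$$

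The right sides extend any solution to a radiating solution of (2.1). In particular the homogeneous system has only the trivial solution.

Convolution with $G_\zeta-(4\pi|x|)^{-1}$ maps $L^2(B)$ into $H^4_{\rm loc}$. So the system is a compact perturbation of the diagonal system with entries $I+\mathbf 1_B\mathsf P(\gamma-1)$ and $I+\mathbf 1_B\mathsf P(\mu-1)$, where $\mathsf P$ is the orthogonal projection of $L^2(\mathbb R^3)^3$ onto gradient fields. The operator $I+\mathsf P(\gamma-1)$ is block triangular with diagonal blocks $I$ and $\mathsf P\gamma\mathsf P$, so it is invertible by the Lax–Milgram theorem. Its compression to $L^2(B)^3$ is invertible because $\gamma-1$ is supported in $B$. The same holds for $\mu$, and the Fredholm alternative gives existence.

Finally, the CGO solution is $X^0$ plus the radiating solution with source $((\gamma-1)E^0,(\mu-1)H^0)$. ∎

### 3.2. Perturbed data

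Let two media satisfy the hypothesis of Theorem 1.1. An index $j\in\{1,2\}$ refers to the medium. By the definition of the distance, every solution $X_1$ of (1.1) for the first medium can be written in $\Omega$ as

$$X_1=\widetilde X_2+X^*+X_0,\qquad X_0\in\mathcal H_0,\qquad\|X^*\|_{\mathcal H}\lesssim\varepsilon\|X_1\|_{L^2(\Omega)}, \tag{3.2}$$

where $\widetilde X_2$ is a solution for the second medium. We used that the norms of $\mathcal H$ and $L^2(\Omega)$ are equivalent on solutions.

**Lemma 3.3.** *On $\partial\Omega$ we have $|\gamma_1-\gamma_2|+|\mu_1-\mu_2|\lesssim\varepsilon$.*

*Proof.* The bilinear form

$$\int_\Omega H_2\cdot\nabla\times E_1-E_1\cdot\nabla\times H_2-H_1\cdot\nabla\times E_2+E_2\cdot\nabla\times H_1$$

is bounded on $\mathcal H$. It vanishes when its first argument lies in $\mathcal H_0$, and on two solutions for the same medium. Evaluating it on solutions $X_1,X_2$ for the two media and using (3.2), we get

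$$\Big|\int_\Omega(\gamma_1-\gamma_2)E_1\cdot E_2-(\mu_1-\mu_2)H_1\cdot H_2\Big|\lesssim\varepsilon\|X_1\|_{L^2(\Omega)}\|X_2\|_{L^2(\Omega)}. \tag{3.3}$$

Fix $x_0\in\partial\Omega$. For small $h>0$ choose $z$ in an exterior cone, with $|z-x_0|=h$ and $\operatorname{dist}(z,\Omega)\gtrsim h$. For a real unit vector $e_1$ put

$$F=\nabla\times\frac{e_1}{|x-z|},\qquad E^*=\nabla\times F .$$

In $\Omega$ the field $E^*$ is a real gradient field, and $|E^*|$ is comparable to $|x-z|^{-3}$. By the interior cone condition, $\|E^*\|_{L^2(\Omega)}^2$ is comparable to $h^{-3}$.

The pair $(E^*,-i\omega\gamma_j(x_0)F)$ solves (1.1) for the $j$th medium up to a residual $O(|x-z|^{\alpha-3})$. The norm of this residual in $L^2(\Omega)$ is $O(h^{\alpha-3/2})$. Remove it by Lemma 3.2(ii), using $\tau=\tau_0$ and an admissible $\zeta$, which exists by (3.1). We obtain exact solutions with

$$\|E_j-E^*\|_{L^2(\Omega)}+\|H_j\|_{L^2(\Omega)}\lesssim h^{\alpha-3/2}.$$

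Now (3.3) gives $|\gamma_1(x_0)-\gamma_2(x_0)|\lesssim\varepsilon+h^\alpha$, and we let $h\to0$. The symmetry $(E,H,\gamma,\mu)\mapsto(H,-E,\mu,\gamma)$ gives the estimate for $\mu$. ∎

Theorem 1.1 is trivial when $\varepsilon$ is bounded below, so we assume that $\varepsilon$ is small. Extend $\gamma_2-\gamma_1$ and $\mu_2-\mu_1$ from $\partial\Omega$ to the exterior by McShane's formula, truncation at level $C\varepsilon$ and a cutoff. Add these functions to the extension of the first medium. With this new extension of the second medium, all the a priori bounds persist, and the two media differ by $O(\varepsilon)$ outside $\Omega$.

**Lemma 3.4.** *If $\zeta$ is admissible for both media, then $|\mathbf t_1(\xi,\zeta)-\mathbf t_2(\xi,\zeta)|\le\varepsilon e^{C\tau}$.*

*Proof.* Let $X_j$ be the CGO solutions. With the notation of (3.2), set $\widetilde X=X_1-X_0$, where $X_0$ is extended by zero. Then $\widetilde X$ is locally in $H(\operatorname{curl})^2$ and equals $X_1$ outside $\Omega$. It solves (2.1) for the second medium with a source of norm at most $\varepsilon e^{C\tau}$.

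The difference $\widetilde X-X_2$ is radiating, so Lemma 3.2 bounds its norm in $L^2(B)$ by $\varepsilon e^{C\tau}$. Take $\chi\in C_c^\infty(B)$ equal to $1$ near $\overline{B_0}$. By (2.6),

$$\mathbf t_1-\mathbf t_2=\big\langle\widetilde X-X_2,\ (\Delta+\omega^2)(\chi e^{-i(\zeta+\xi)\cdot x})\big\rangle,$$

and the claim follows. ∎

### 3.3. Truncation of the scattering transform

The second-order part of $\mathbf t$ consists of bilinear expressions in $(f,g)$ of two types:

$$c\,\widehat{(Sf\,Ug)}(\xi)\qquad\text{and}\qquad c\int\widehat{Uf}(\xi-\eta)\,\frac{((\zeta+\eta)/\tau)^\beta}{p_\zeta(\eta)}\,\widehat{U'g}(\eta)\,d\eta,\quad|\beta|\le2. \tag{3.4}$$

Here $c=c(\xi/\tau,\zeta/\tau)$ is a fixed smooth function on $\mathbb R^3\times(\mathbb C^3\setminus\{0\})$. We call the two types *local* and *non-local*.

Let $f,g$ be supported in $\overline{B_0}$. By Lemma 3.1(i), the fraction in a non-local term may be replaced by a symbol that is $O(W_\zeta)$. Since $W_\zeta(\eta)=W_{-\zeta-\xi}(\xi-\eta)$, such a term is at most

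$$C\min\Big(\|Uf\|_2\,\|W_\zeta\widehat{U'g}\|_2,\ \ \|W_{-\zeta-\xi}\widehat{Uf}\|_2\,\|U'g\|_2\Big). \tag{3.5}$$

**Lemma 3.5.** *There is a finite sum $\mathcal Q(f,g)$ of terms (3.4), independent of the medium, with the following property. Put*

$$q=\Delta a^\sharp+A\cdot A+\omega^2-\kappa^2,\qquad\mathcal E=\tau^{4\delta-1}N(\zeta)N(-\zeta-\xi)+\tau^{-5/8}.$$

*If $\zeta$ is admissible and $|\xi|\le2\tau^{1/8}$, then*

$$\frac{\tau\bar\zeta}{|\zeta|^2}\cdot\mathbf t^E=\hat q(\xi)+\mathcal Q(a,a)+O(\mathcal E),\qquad
\mathbf t^H=-2\,\widehat{(\kappa-\omega)}(\xi)\,\frac{\xi\times\zeta}{\tau}+O(\mathcal E).$$

*Proof.* Write $N=N(\zeta)$, $N'=N(-\zeta-\xi)$ and $e^{-i\zeta\cdot x}Y=y+\mathsf u$. Then

$$\mathsf u=-g_\zeta*\mathcal V(y+\mathsf u),\qquad\mathbf t=\widehat{\mathcal V(y+\mathsf u)}(\xi).$$

Put $\mathsf u_1=-g_\zeta*\mathcal V_1y$ and $\mathsf u_2=\mathsf u-\mathsf u_1$. By the definition of $N$, we have $\|\mathsf u_1\|_{L^2(B)}\lesssim\tau^{-\alpha}N$. Moreover,

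$$(I+K)\mathsf u_2=-g_\zeta*(\mathcal V_2y+\mathcal V\mathsf u_1)\quad\text{in }B.$$

The right side has the form $\sum m_\beta(D)F_\beta$ with $\|F_\beta\|_2\lesssim\tau^{2\delta}N$. Lemma 3.2(i) gives $\|\mathsf u_2\|_{L^2(B)}\lesssim\tau^{2\delta-1}N$.

Inserting this bound into $\mathsf u_2=-g_\zeta*(\mathcal V_2y+\mathcal V\mathsf u_1+\mathcal V\mathsf u_2)$ shows that $\mathsf u_2=\sum m_\beta(D)F'_\beta$ in $B$, with $\|F_\beta'\|_2\lesssim\tau^{3\delta}N$. As in (3.5), we conclude that

$$|\widehat{\mathcal V_1\mathsf u_2}(\xi)|\lesssim\tau^{-\alpha}N'\,\tau^{3\delta}N,\qquad|\widehat{\mathcal V_2\mathsf u}(\xi)|\lesssim\tau^{2\delta}\,\tau^{2\delta-1}N .$$

Consequently

$$\mathbf t=\widehat{\mathcal V_1y}(\xi)+\widehat{\mathcal V_2y}(\xi)-\big(\mathcal V_1\,g_\zeta*\mathcal V_1y\big)^{\wedge}(\xi)+O(\mathcal E). \tag{3.6}$$

The three displayed terms are linear in $y$. By (2.2), (2.3) and (3.5), their norms as functions of $y$ are $O(\langle\xi\rangle^2)$, $O(\tau^{2\delta})$ and $O(\tau^{2\delta}N)$. So (2.5) allows us to replace $y$ by $(\zeta/\tau,0)$. We may also discard $\mathcal V_3$.

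Using $\xi\cdot\zeta=-|\xi|^2/2$, $\zeta\cdot\zeta=\omega^2$ and $|\widehat{a^\flat}|\lesssim\tau^{-\alpha}$, we compute

$$\begin{aligned}\big(\mathcal L_a\,\zeta/\tau\big)^\wedge(\xi)&=\tau^{-1}\widehat{a^\sharp}(\xi)\big(-|\xi|^2\zeta+2(\xi\cdot\zeta)\xi\big)+2\tau^{-1}\widehat{a^\flat}(\xi)\big((\zeta+\xi)\cdot\zeta\big)(\zeta+\xi)\\&=\widehat{\Delta a^\sharp}(\xi)\,\zeta/\tau+O(\tau^{-5/8}),\end{aligned}$$

$$\big(\mathcal K_a\,\zeta/\tau\big)^\wedge(\xi)=-\big(2\,\widehat{(\kappa-\omega)}(\xi)+\widehat{\kappa\rho_a}(\xi)\big)\,\xi\times\zeta/\tau .$$

The term containing $\kappa\rho_a$ is $O(\tau^{1/8-\alpha})$. Since $\mathcal V_1$ is block diagonal, the second line is the only contribution to $\mathbf t^H$.

In $\mathbf t^E$, the operator $\mathcal N_a$ produces local terms and the third term of (3.6) produces non-local terms. Their product with $\tau\bar\zeta/|\zeta|^2$ defines $\mathcal Q$. ∎

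For fixed $\xi$ we know only that $\mathcal Q(a,a)$ is about $\tau^{2\delta}$. Taking the $L^2$ norm of this bound over $|\xi|\le2M$ would lose a factor $M^{3/2}$, which is too much. The next lemma removes the loss by averaging over the frequencies (2.7).

**Lemma 3.6.** *Let $\tau=M^8$. On the ball $|\xi|\le2M$, the function $\xi\mapsto\mathbb E_\xi\mathcal Q(a,a)$ is the sum of a function with $L^2$ norm $\lessapprox\tau^{2\delta}$ and a function with $L^1$ norm $\lessapprox\tau^{2\delta}$.*

*Proof.* A local term has $L^2$ norm at most $C\|Sa\|_\infty\|Ua\|_2\lesssim\tau^{2\delta}$. Write a non-local term as

$$\int\hat F(\xi-\eta)\hat F'(\eta)\,m(\xi,\zeta,\eta)\,d\eta,\qquad F=Ua,\quad F'=U'a .$$

Let $\zeta^0=r(\theta_1+i\theta_2)$, so that $|\zeta-\zeta^0|\lesssim M$. Put $m^0=m(0,\zeta^0,\eta)\mathbf 1_{\{|\eta|>4M\}}$.

*The contribution of $m-m^0$.* Let $\eta^\perp$ be the component of $\eta$ orthogonal to $\xi$. It is also the corresponding component of $\eta-\xi$. For fixed $\xi$, both $p_\zeta(\eta)$ and $p_{\zeta^0}(\eta)$ have density $O((\tau|\eta^\perp|)^{-2})$ in $\mathbb C$. Hence either of them satisfies

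$$\mathbb E_\xi|p|^{-t}\lesssim(\tau|\eta^\perp|)^{-t},\qquad t\in\{1,3/2\}.$$

The mean of $|\eta^\perp|^{-t}$ over $\theta$ is a constant multiple of $|\eta|^{-t}$.

We estimate the expectation $\mathbb E$ of the absolute value of the integral in three regions. In each region we bound the product of the two Fourier transforms by the sum of their squares. In the square evaluated at $\xi-\eta$, we change variables before averaging over $\theta$.

For $|\eta|\le4M$, (2.2) gives the bound

$$CM^4\tau^{-1}\int|\hat a(\eta)|^2|\eta|^{-1}d\eta\lesssim M^4/\tau .$$

For $4M<|\eta|\le20\tau$, we use $|p_\zeta-p_{\zeta^0}|\lesssim M|\eta|$ and the elementary inequality

$$|1/p-1/p'|\le2|p-p'|^{1/2}\big(|p|^{-3/2}+|p'|^{-3/2}\big).$$

The numerator of $m$ changes by $O(M/\tau)$. Thus

$$\mathbb E_\xi|m-m^0|\lesssim(M/\tau)^{1/2}\,\tau^{-1}|\eta|^{1/2}|\eta^\perp|^{-3/2}.$$

In this region $|\xi-\eta|$ is comparable to $|\eta|$. By (2.3) and interpolation, the contribution is at most

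$$C(M/\tau)^{1/2}\tau^{-1}\big(\|F\|_{H^{-1/2}}^2+\|F'\|_{H^{-1/2}}^2\big)\lesssim(M/\tau)^{1/2}\tau^{2\delta}.$$

For $|\eta|>20\tau$, we have $|m-m^0|\lesssim M\tau^{-3}$, which contributes $O(M\tau^{2\delta-1})$.

These bounds are uniform in $|\xi|\le2M$. After multiplication by the volume $CM^3$, each is $O(\tau^{2\delta})$. This is the $L^1$ part.

*The contribution of $m^0$.* It suffices to treat directions $\theta$ in a closed hemisphere $\Sigma$. Near $\Sigma$ choose a smooth reference frame, and let $\vartheta(\theta)$ be its vector $\theta_1+i\theta_2$. Then $\zeta^0=\tau\lambda\vartheta$, where $\lambda\in\mathbb C$ has a smooth density supported in $1<|\lambda|<2$. For $|\eta|>4M$, the symbol $\mathfrak m_\theta=\mathbb E_\xi m^0$ is therefore a finite sum of terms

$$\Big(\frac\eta\tau\Big)^{\beta}\frac1{|\eta|^2}\,\Psi\Big(\theta,\frac{\tau\,\vartheta\cdot\eta}{|\eta|^2}\Big),\qquad\Psi(\theta,z)=\int_{\mathbb C}\frac{\Phi(\theta,\lambda)}{1+2\lambda z}\,d\lambda,\qquad|\beta|\le2,$$

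with $\Phi$ smooth and supported in $1<|\lambda|<2$.

The function $\Psi$ is smooth for $|z|<1/5$. For $z\ne0$ it is $(2z)^{-1}$ times the Cauchy transform of $\Phi$, evaluated at $-1/(2z)$, and this Cauchy transform is smooth on $\mathbb C$. Hence

$$|\nabla_\theta^j\nabla_z^k\Psi|\lesssim\langle z\rangle^{-1-k}.$$

Consider a dyadic shell $L<|\eta|\le2L$ with $L\ge4M$, and put $\phi=\min(1,L/\tau)$. Since $|\vartheta\cdot\eta|=|\eta^\perp|$, we obtain for $j\le2$

$$|\nabla_\theta^j\mathfrak m_\theta(\eta)|\lesssim\phi^{-j}(\phi\tau)^{-2}\Big(1+\frac{|\eta^\perp|}{\phi|\eta|}\Big)^{-1},\qquad
\int_\Sigma|\nabla^j_\theta\mathfrak m_\theta(\eta)|^2d\theta\lessapprox\phi^{2-2j}(\phi\tau)^{-4}. \tag{3.7}$$

Let $F'_L$ be the Fourier restriction of $F'$ to this shell. Then $\|F_L'\|_2\lesssim(\phi\tau)^2L^{-\alpha}$ by (2.2). Only frequencies $|\xi-\eta|\le3L$ of $F$ occur, so we may replace $F$ by a smooth low-pass part $F_L=Ua_L$ at that scale. It satisfies

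$$\|F_L\|_\infty\lesssim(\phi\tau)^{2-\alpha}.$$

For $L\ge\tau$ this is (2.3). For $L\le\tau$ it follows from $\|Ua_L\|_\infty\lesssim\|\nabla^2a_L\|_\infty$, which holds because $\varphi$ is even.

Now treat $\theta$ and $\xi$ as independent variables, and set

$$\mathcal I(\theta,\xi)=\big(F_L\,\mathfrak m_\theta(D)F_L'\big)^\wedge(\xi).$$

The Sobolev inequality on the two-dimensional set $\Sigma$, at scale $\phi$, reads

$$\sup_\theta|\mathcal I|^2\lesssim\sum_{j\le2}\phi^{2j-2}\int_\Sigma|\nabla_\theta^j\mathcal I|^2d\theta .$$

Integrate it in $\xi$, and use Plancherel's theorem and (3.7). The result is

$$\Big\|\sup_\theta|\mathcal I(\theta,\cdot)|\Big\|_2\lessapprox\|F_L\|_\infty(\phi\tau)^{-2}\|F'_L\|_2\lesssim\min(L,\tau)^{2-\alpha}L^{-\alpha}.$$

This bounds $\mathcal I(\xi/|\xi|,\xi)$ in particular. The sum over dyadic $L$ is $\lessapprox\tau^{2-2\alpha}=\tau^{2\delta}$. This is the $L^2$ part. ∎

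## 4. Extending the estimates to a stability theorem

We now carry out Method 1. Put $T=c\log(1/\varepsilon)$, with $c$ so small that the bound in Lemma 3.4 is at most $\varepsilon^{1/2}$ for $\tau\le T$. For small $\varepsilon$ it is then at most $\tau^{-1}$. Define

$$w=a_1-a_2,\qquad\Theta=\widehat{(q_1-q_2)}(\xi)+\mathcal Q(a_1,a_1)-\mathcal Q(a_2,a_2).$$

**Lemma 4.1.** *For $\tau_0\le\tau\le T$ and every radius $0<|\xi|\le2\tau^{1/8}$,*

$$\mathbb E|\Theta|+\mathbb E\big(|\xi|\,|\widehat{(\kappa_1-\kappa_2)}(\xi)|\big)\lessapprox\tau^{4\delta-1/2}.$$

*Proof.* Note that $|\xi\times\zeta|\ge r|\xi|\ge\tau|\xi|$. If $\zeta$ is admissible for both media, Lemmas 3.4 and 3.5 bound the integrand by $C(\mathcal E_1+\mathcal E_2)$. By (3.1), the expectation of this quantity is $\lessapprox\tau^{4\delta-1}+\tau^{-5/8}$.

The remaining event has probability $\lessapprox\tau^{4\delta-1}$. On it, (2.3) and (3.5) bound the integrand by

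$$C\tau^{1/4}+C\tau^{2\delta}\big(N_1(\zeta)+N_2(\zeta)\big).$$

By the Cauchy–Schwarz inequality its contribution is $\lessapprox\tau^{4\delta-3/4}+\tau^{2\delta}\tau^{2\delta-1/2}$. ∎

Since $\delta<1/17$, we can fix exponents $s,s'$ with

$$1+\delta<s<s'<2-16\delta,\qquad s<3/2 . \tag{4.1}$$

This choice is the source of the threshold $16/17$. Let $w_M$ be the smooth Littlewood–Paley piece of $w$ with frequencies in $M/2\le|\xi|\le2M$.

**Lemma 4.2.** *For $1\le M\le T^{1/8}$ we have $\|w_M\|_2\lesssim M^{-s'}$.*

*Proof.* The claim is trivial for bounded $M$. Otherwise take $\tau=M^8$. We have

$$\begin{aligned}-|\xi|^2\hat\varphi(\xi/\tau)\hat w(\xi)={}&\mathbb E_\xi\Theta-\mathbb E_\xi\big(\mathcal Q(a_1,a_1)-\mathcal Q(a_2,a_2)\big)\\&-\big(A_1\cdot A_1-A_2\cdot A_2-\kappa_1^2+\kappa_2^2\big)^\wedge(\xi).\end{aligned}$$

By Lemma 4.1, the $L^1$ norm of the first term over $|\xi|\le2M$ is

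$$\lessapprox M^3\tau^{4\delta-1/2}=M^{32\delta-1}\le M^{16\delta}.$$

The second term is controlled by Lemma 3.6, where $\tau^{2\delta}=M^{16\delta}$. The third has $L^2$ norm $O(M^{16\delta})$ by (2.3).

Also $\hat\varphi(\xi/\tau)\ge1/2$ on this ball. So $w_M$ is the sum of an $L^2$ function and an $L^\infty$ function, both with norm $\lessapprox M^{16\delta-2}$. This bounds $\|w_M\|_{L^2(B)}$. Outside $B$ the $L^2$ norm of $w_M$ is $O(M^{-2})$, because $w$ is bounded and supported in $\overline{B_0}$. The strict inequality in (4.1) absorbs the logarithms. ∎

*Proof of Theorem 1.1.* Take $\tau=T^{1/16}$. Lemma 4.2 applies for $M\le\tau^2$, and $\|w_M\|_2\lesssim M^{-\alpha}$ holds for all $M$. Summing over dyadic $M$, we find

$$\|\ell^2\hat w\|_2\lesssim\tau^{2-s},\qquad\|w^\sharp\|_{H^s}\lesssim1. \tag{4.2}$$

Indeed, the frequencies above $\tau^2$ contribute $O(\tau^{2-2\alpha})$ to the first norm. They contribute $O(\tau^{2s-2-2\alpha})$ to the second, because $|\hat\varphi(\xi)|\lesssim\langle\xi\rangle^{-2}$.

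*Cancellation of the second-order terms.* By bilinearity,

$$\mathcal Q(a_1,a_1)-\mathcal Q(a_2,a_2)=\mathcal Q(w,a_1)+\mathcal Q(a_2,w).$$

In a non-local term, apply (3.5) with the unweighted norm on the factor containing $w$. By (3.1) and (4.2), the expectation of its absolute value is $\lessapprox\tau^{2-s}\tau^{-\alpha}$.

In a local term, use (2.2) and $\ell(\eta)\lesssim\langle\xi\rangle\ell(\xi-\eta)$. This bounds it by

$$C\langle\xi\rangle\,\tau^{-1}\|\ell^2\hat w\|_2\,\|\ell\hat a_j\|_2\lesssim\langle\xi\rangle\,\tau^{2-s-\alpha}.$$

Fix $0<\sigma_0<\min(s-1-\delta,\ 1/2-4\delta)$. Lemma 4.1 now gives, for $0<|\xi|\le2\tau^{1/8}$,

$$\mathbb E|\widehat{(q_1-q_2)}(\xi)|\lesssim\langle\xi\rangle\tau^{-\sigma_0},\qquad\mathbb E|\widehat{(\kappa_1-\kappa_2)}(\xi)|\lesssim|\xi|^{-1}\tau^{-\sigma_0}. \tag{4.3}$$

Put $L=\tau^{\sigma_0/5}$. The functions $\kappa_j$ are uniformly bounded in $C^{0,\alpha}$. Splitting their difference at frequency $L$, we obtain

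$$\|\kappa_1-\kappa_2\|_\infty\lesssim L^2\tau^{-\sigma_0}+L^{-\alpha}\lesssim L^{-\alpha}. \tag{4.4}$$

*The energy estimate.* Let $\Gamma=e^{a_1^\sharp+a_2^\sharp}$. The arguments of $\gamma_1$ and $\gamma_2$ lie in a fixed interval $[-\theta_0,\theta_0]$ with $\theta_0<\pi/2$. Since $\varphi\ge0$, the argument of $\Gamma$ lies in the same interval. Hence $\operatorname{Re}\Gamma\gtrsim1$. Define

$$F=\Gamma^{-1}\nabla\cdot(\Gamma\nabla w^\sharp)=\Delta w^\sharp+(A_1+A_2)\cdot\nabla w^\sharp=(q_1-q_2)+(\kappa_1^2-\kappa_2^2).$$

The function $\Phi=\Gamma\,\overline{w^\sharp}$ is supported in $B$ and uniformly bounded in $C^{0,\alpha}$. Integration by parts gives

$$\|\nabla w^\sharp\|_2^2\lesssim\Big|\int F\,\Phi\,dx\Big| .$$

Split $\Phi=\Phi_{\rm lo}+\Phi_{\rm hi}$ smoothly, with $\widehat{\Phi_{\rm lo}}$ supported in $|\xi|\le2L$. By (4.3) and (4.4),

$$\Big|\int F\,\Phi_{\rm lo}\Big|\lesssim L^4\tau^{-\sigma_0}+L^{-\alpha}\lesssim L^{-\alpha}.$$

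Since $2-s<\alpha$, the functions $a_j^\sharp$ are bounded in $H^{2-s}$, and

$$\|\Phi_{\rm hi}\|_{H^{2-s}}\lesssim L^{-(s-1-\delta)},\qquad\|\Phi_{\rm hi}\|_{C^{0,1/2}}\lesssim L^{1/2-\alpha}.$$

Functions in $C^{0,1/2}$ are multipliers of $H^{s-1}$, because $0<s-1<1/2$. Thus (4.2) gives

$$\begin{aligned}\Big|\int F\,\Phi_{\rm hi}\Big|&\lesssim\|w^\sharp\|_{H^s}\|\Phi_{\rm hi}\|_{H^{2-s}}+\|a_1^\sharp+a_2^\sharp\|_{H^{2-s}}\|\Phi_{\rm hi}\nabla w^\sharp\|_{H^{s-1}}\\&\lesssim L^{-(s-1-\delta)}+L^{1/2-\alpha}.\end{aligned}$$

We have shown that $\|\nabla w^\sharp\|_2$ is bounded by a negative power of $\tau$. By Poincaré's inequality the same holds for $\|w^\sharp\|_2$. Interpolation with the Hölder bound gives

$$\|w\|_\infty\lesssim\|w^\sharp\|_2^{2\alpha/(2\alpha+3)}+\tau^{-\alpha}.$$

This controls $\gamma_1-\gamma_2=e^{2a_1}-e^{2a_2}$. Since $\omega^2\gamma_j\mu_j=\kappa_j^2+O(\tau^{-\alpha})$, (4.4) then controls $\mu_1-\mu_2$. Both differences are bounded by a negative power of $\tau=(c\log(1/\varepsilon))^{1/16}$, which is the stated estimate.

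If the Cauchy data coincide, the estimate holds for every $\varepsilon\in(0,1/2)$. Letting $\varepsilon\to0$ gives uniqueness. ∎

## 5. Conclusions

Theorem 1.1 shows that Lipschitz regularity is not the threshold for the inverse boundary value problem of electromagnetism. Boundary data at one frequency determine Hölder continuous parameters of any order above $16/17$, with logarithmic stability. The proof uses the scattering transform only at finite complex frequencies, coupled to the real frequency. Its magnetic component determines the product $\gamma\mu$. Its electric component first gives extra regularity for $\log\gamma_1-\log\gamma_2$ and then an elliptic equation for it.

The exponent $16/17$ comes from the estimates, and we do not claim that it is optimal. It is larger than the exponent obtained for the scalar problem in [Pre26]. The sharp Hölder threshold for (1.1) is not determined here.
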